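# The cabling conjecture for positive and homogeneous knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the cabling conjecture for all homogeneous knots, and in particular for all positive knots and all closures of positive braids. For positive knots this removes the slope $2g-1$ left open by Lidman and Sivek. The proof adapts Krishna's count of unlinked decomposing discs, applying it directly to an essential planar surface.

## 1. Introduction

The cabling conjecture of González-Acuña and Short [GS] says that if a Dehn surgery on a nontrivial knot $K\subset S^3$ is reducible, then $K$ is a $(u,v)$-cable and the slope is $uv$. Torus knots count as cables of the unknot.

### Previous results

The conjecture is known for:

- torus knots [Mo] and satellite knots [S2];
- alternating knots [MT] and arborescent knots [W];
- symmetric knots [EM, HS];
- knots of genus one [BZ] or of bridge number at most five [Gr].

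Taut foliations give further families [R, DR, Sa].

For positive knots the best result is due to Lidman and Sivek [LS]. They proved that a reducible surgery on a non-cable positive knot of genus $g$ has slope $2g-1$, and they excluded this slope when $g=2$. Bennequin's inequality keeps their Legendrian surgery argument from reaching $2g-1$.

For positive braid knots, Krishna [K] constructed co-oriented taut foliations at slopes below $g+1$ when $g\ge2$, and Nie [N] did so at all slopes below $2g-1$. Such foliations cannot settle the last slope in general, since that surgery can be an L-space. To my knowledge the conjecture was open even for positive braid knots.

### New results

The *Seifert graph* of an oriented diagram has a vertex for each Seifert circle and an edge for each crossing. The diagram is *homogeneous* [C] if, within each block of this graph, all crossings have the same sign. Alternating diagrams, positive diagrams and closed homogeneous braids are homogeneous.

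A diagram is *reduced* if its Seifert graph has no bridge. A bridge is a nugatory crossing, and untwisting it preserves homogeneity.

**Theorem A.** *The cabling conjecture holds for every knot with a homogeneous diagram.*

This follows from a bound on boundary slopes. A surface is *essential* if it is connected, incompressible and boundary-incompressible.

**Theorem B.** *Let $K$ be a nontrivial knot with a reduced homogeneous diagram having $c$ crossings and $n$ Seifert circles. Suppose its exterior contains an essential planar surface with $m\ge2$ boundary components, of integer slope $p>0$. Then every crossing is positive, and*
$$p\ \ge\ c-n+\frac4m\ >\ 2g(K)-1 .$$

**Corollary C.** *If the $(u,v)$-cable of a nontrivial knot $J$ is homogeneous, where $u\ge2$ and $v>0$, then it is a positive knot and $v\ge u(2g(J)-1)+2$.*

Besides standard cut-and-paste topology, we use three results. Suppose $K$ is nontrivial and $S^3_p(K)$ is reducible.

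- **(Q1)** The slope $p$ is a nonzero integer [G2, GL].
- **(Q2)** If $K$ is hyperbolic, then $|p|\le 2g(K)-1$ [MS].
- **(Q3)** If $K$ is not hyperbolic, then $K$ is a $(u,v)$-cable and $p=uv$ [Mo, S2].

### Method and credits

Krishna [K] reads Gabai's product discs [G1] off a braid diagram and co-orients them so that their contributing ends are unlinked along the knot. Each unlinked end adds one unit to the range of slopes with taut foliations.

We show that ends which are unlinked, in an order-theoretic sense, also force up the slope of any essential planar surface. No foliation is built, so there are no sink discs to avoid, and the count can reach $2g+1$. For non-fibred knots we also use discs that are not product discs.

Several other ingredients have known sources.

- The order on arcs is that of Honda, Kazez and Matić [HKM].
- Bounding twisting by counting saddles is in the spirit of Ito and Kawamuro [IK].
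- For fibred knots, Theorem 2.1 parallels the degeneracy slope bound of Gabai and Oertel [GO].
- Section 3 uses Scharlemann's index of a parameterizing surface [S1].
- The balls in Section 5 are essentially the lower polyhedra of Futer, Kalfagianni and Purcell [FKP].

## 2. Steps

Let $K$ be a nontrivial oriented knot with exterior $X$, and let $F\subset X$ be a connected incompressible Seifert surface. *Forward* means in the direction of $K$.

Cutting $X$ along $F$ gives an irreducible manifold $W$ with
$$\partial W=R_-\cup A\cup R_+ .$$
Here $R_\pm$ are copies of $F$, and $A=\partial F\times[-1,1]$ is fibred by meridional arcs. Choose the labels so that a curve of positive slope, traversed forward, crosses $A$ from $R_-$ to $R_+$. Put $\hat R_\pm=R_\pm\cup A$.

**Directions.** Fix a boundary line $\lambda$ of the universal cover $\tilde F$. Let $\tau$ be the generator of its stabilizer that translates forward. A *direction* is a boundary line of $\tilde F$ other than $\lambda$. A lift of an essential arc that starts on $\lambda$ has a direction, namely the line on which it ends.

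The circle at infinity orders the directions linearly. We choose the order so that:

> If two disjoint arcs start on $\lambda$, the direction of the one starting earlier is $\le$ that of the other.

For any direction $\alpha$, the sequence $\tau^k\alpha$, $k\in\mathbb Z$, is increasing and unbounded both ways.

**Discs.** A *decomposing disc* is a co-oriented, properly embedded disc in $W$ that meets $A$ in a nonempty set of spanning arcs, its *ends*, and meets $R_\pm$ in essential arcs, its *sides*. It is a *product disc* if it has two ends.

An end is *positive* if the $+$ side of the disc is the forward side there, and *negative* otherwise. Every side joins a positive end to a negative end.

A *step* $\nu$ is a lift of a positive end to $\lambda\times[-1,1]$. The adjacent sides in $R_-$ and $R_+$ lift to arcs starting on $\lambda$. Call their directions $\alpha(\nu)$ and $\beta(\nu)$ respectively.

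**Taut systems.** Let $\Sigma$ be a finite union of disjoint decomposing discs, and let $W'$ be $W$ cut along $\Sigma$. Let $\Sigma^\pm\subset\partial W'$ be the copy of $\Sigma$ on its $\pm$ side. Set
$$V_\pm=(\hat R_\pm\text{ cut along }\partial\Sigma)\cup\Sigma^\pm\ \subset\ \partial W' .$$
In this paper, $\Sigma$ is *taut* if $V_+$ and $V_-$ are connected and incompressible in $W'$.

**Theorem 2.1.** *Suppose $X$ contains an essential planar surface $P$ with $m\ge2$ boundary components, of integer slope $p>0$.*

1. *Every step $\nu$ of a product disc or of a taut system satisfies $\alpha(\nu)<\beta(\nu)$.*
2. *Let $\Sigma_1,\Sigma_2$ be taut systems. Let $\nu_1,\dots,\nu_N$ be steps, each belonging to a product disc, to $\Sigma_1$, or to $\Sigma_2$. Extend the sequence by $\nu_{j+N}=\tau\nu_j$. If $\beta(\nu_j)\le\alpha(\nu_{j+1})$ for all $j$, then*
$$pm\ge Nm-2(m-2).$$

The product discs and the two systems are allowed to intersect one another.

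## 3. An index estimate

Call a compact, oriented, properly embedded surface $Q\subset W$ *admissible* if:

- it meets $A$ in spanning arcs, called *corners*;
- every component has a corner;
- all arcs of $Q\cap R_\pm$ are essential (closed curves are also allowed).

Define
$$a(Q)=\tfrac12\#\{\text{corners}\}-\chi(Q)\ \ge\ 0 .$$

An *$R$-compression* of $Q$ is a boundary compression towards $R_+$ or $R_-$, along an arc of $Q$ that does not cut off a disc without corners. Call $Q$ *tight* if it is admissible, incompressible, and has no $R$-compression.

If $Q$ is tight, its double along $\hat R_\pm$ is incompressible. The loop theorem then gives the following standard fact.

**(3.1)** An arc in $Q$ that is homotopic in $W$ into $\hat R_\pm$, rel endpoints, cuts off a disc from $Q$ whose remaining boundary lies in $\hat R_\pm$.

Like a step, a lifted corner $q$ has directions $\alpha(q)$ in $R_-$ and $\beta(q)$ in $R_+$. We say that $q$ *overtakes* a step $\nu$ if
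$$\alpha(q)<\alpha(\nu)\qquad\text{and}\qquad\beta(q)\ge\beta(\nu).$$
A corner of $Q$ overtakes $\nu$ if one of its lifts does.

**Lemma 3.2.** *Let $Q$ be tight.*

(a) *No corner overtakes a step of a product disc.*

(b) *If $\Sigma$ is taut, at most $a(Q)$ corners overtake some step of $\Sigma$.*

*Proof.* In case (a), let $\Sigma$ denote the product disc.

**Position.** Isotope $Q$, preserving $R_\pm$ and $A$, to achieve the following.

- (P1) In $R_\pm$, the curves $\partial Q$ and $\partial\Sigma$ form no bigons and no half-bigons against $\partial R_\pm$. In $A$ they form no bigons.
- (P2) An arc of $Q\cap R_+$ that is parallel to sides of $\Sigma$ lies on the $+$ side of each of them.

The only obstruction to (P2) would be two consecutive parallel sides whose $-$ sides face each other. This cannot occur in (a). In (b), the rectangle between them in $\hat R_+$ would be a component of $V_+$ missing $\Sigma^+$, contrary to connectedness.

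Subject to (P1) and (P2), minimize $|\partial Q\cap\partial\Sigma|$. Remove the closed curves of $Q\cap\Sigma$ by incompressibility and irreducibility. Call the remaining arcs of $Q\cap\Sigma$ *chords*.

Orient each corner from $R_-$ to $R_+$. A lifted corner meets each lifted end at most once, so it crosses ends either always forward or always backward. If it overtakes $\nu$, then by (P1) and (P2) it starts behind $\nu$ and finishes ahead of $\nu$. It therefore crosses $\nu$ forward, from the $-$ side to the $+$ side.

**Returns.** For a side $s\subset R_\pm$, let $\hat s\subset\hat R_\pm$ be $s$ together with its two adjacent ends. A *return* is a subarc of $\partial Q\cap\hat R_\pm$ that has both endpoints on some $\hat s$ and is homotopic into $\hat s$, rel endpoints, in $\hat R_\pm$.

By (P1), a lifted component of $Q\cap R_\pm$ meets a lifted side at most once. It misses the side if they have endpoints on a common boundary line. Hence a return consists of an arc parallel to $s$ and pieces of the two adjacent corners, and its endpoints lie on the two ends in $\hat s$.

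There are no returns in $\hat R_-$. Otherwise, pushing across an innermost bigon would preserve (P1) and (P2) and reduce the number of intersections.

By (3.1) and the incompressibility of $F$, we also have:

**(3.3)** A chord with both endpoints on one $\hat s$ cuts off a disc from $Q$ whose remaining boundary is a return.

**Proof of (a).** Let $s_\pm\subset R_\pm$ be the two sides, and suppose a chord has an endpoint on an end. If its other endpoint is on $\hat s_-$, then (3.3) gives a return in $\hat R_-$. Otherwise (3.3) gives a return with an endpoint in the interior of $s_+$. Both are impossible. So no corner meets an end, and none overtakes a step.

**Proof of (b).** Cut $Q$ along the chords into *pieces*. On the boundary of each piece, label the portions in $R_\pm$ or $\Sigma^\pm$ by $\pm$, and leave the portions in $A$ unlabelled. The *index* of a piece is half the number of sign changes around its boundary, minus its Euler characteristic.

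A point of $\partial Q\cap\partial\Sigma$ in $R_\pm$ accounts for one sign change. A corner crossing $k$ ends gives the sequence
$$-,\ \epsilon_1\mid-\epsilon_1,\ \epsilon_2\mid\ \cdots\ \mid-\epsilon_k,\ + ,$$
where $\epsilon_i$ is the side from which it arrives at the $i$th end, and the bars mark the cuts.

The number of changes within these $k+1$ pairs has the parity of $k+1$. It equals $k+1$ only if every $\epsilon_i$ is $+$. So it is at most $k-1$ if the corner crosses some end from $-$ to $+$. Let $\rho$ be the number of such corners. Each chord has two endpoints and raises $\chi$ by one, so
$$\sum\text{index}\ \le\ a(Q)-\rho .\tag{3.4}$$

A piece of negative index is a disc $E$ whose labels all have one sign, and its index is $-1$. It has a chord in its boundary, since every component of $Q$ has a corner.

The curve $\partial E$ lies in $V_+$ or $V_-$, so it bounds a disc there. Consider the arcs $\hat s$ along which $\Sigma^\pm$ is attached to the rest of $V_\pm$. An outermost such arc in this disc shows that $\partial E$ contains a return, or a chord with both endpoints on one $\hat s$. Since there are no returns in $\hat R_-$, (3.3) shows that the sign of $E$ is $+$.

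We claim that $\partial E$ contains a return in either case. Suppose it contains such a chord, and let $\eta$ be the return given by (3.3). By (P2), $\eta$ lies on the $+$ side of $\hat s$, so $E$ lies in the disc cut off by the chord.

Any other lifted arc $\hat s'$ met by the lift of $\eta$ is met twice, so $s'$ is also parallel to $s$. By (P2), the corner pieces of $\eta$ cross every end from $-$ to $+$. Thus each segment into which $\partial\Sigma$ cuts $\eta$ is adjacent to a $-$ label, except the middle one. So $\partial E$ contains the middle segment, which is a return. This proves the claim.

One endpoint of this return lies on a negative end. The corner there crosses from $-$ to $+$, and hence backward. It is counted in $\rho$, but it overtakes no step. Different discs $E$ contain different arcs of $Q\cap R_+$, so they give different corners.

Suppose there are $d$ discs of negative index and $\ell$ overtaking corners. Then $\rho\ge \ell+d$, and (3.4) gives $-d\le a(Q)-\ell-d$. Hence $\ell\le a(Q)$. ∎

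## 4. Proof of Theorem 2.1

### Making the surface tight

Isotope $P$ so that $\partial P$ meets $\partial F$ in $pm$ points and no circle of $P\cap F$ bounds a disc in $P$. Cut $P$ along $F$ and discard the components without corners. This gives $Q_0\subset W$ with $a(Q_0)\le-\chi(P)=m-2$.

Perform compressions and $R$-compressions for as long as possible, always discarding components without corners. The corners never change.

Each operation lowers $a$ by at least one. An $R$-compression raises $\chi$ by one and creates no disc without corners. A compression raises $\chi$ by two and creates at most one such disc.

All arcs in $R_\pm$ remain essential. Indeed, in the boundary orientation, such an arc joins two corners that cross $A$ in opposite directions. These corners lie on different components of $\partial P$. The arc is homotopic, rel endpoints, to a path in $P$. Since $P$ is essential, that path cannot be homotoped into $\partial X$.

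We end with a tight surface $Q$. Put $a=a(Q)$, and let $\sigma$ be the number of $R$-compressions used. Then
$$a+\sigma\le m-2.\tag{4.1}$$

Initially the arc systems in $R_-$ and $R_+$ are the same system in $F$. So we obtain arc systems
$$\mathcal A_0,\mathcal A_1,\dots,\mathcal A_\sigma$$
in $F$, where $\mathcal A_0$ comes from $Q\cap R_-$ and $\mathcal A_\sigma$ from $Q\cap R_+$. Consecutive systems differ by the effect of one $R$-compression or its inverse.

### Positions

Number the lifts to $\lambda$ of the points of $\partial P\cap\partial F$ by consecutive integers, increasing forward. Let $e^t_i$ be the direction of the arc of $\mathcal A_t$ starting at point $i$. Then $e^t_i\le e^t_{i+1}$ and $e^t_{i+pm}=\tau e^t_i$. For a direction $\gamma$, put
$$\pi_t(\gamma)=\max\{i: e^t_i<\gamma\}.$$
This function is nondecreasing, and $\pi_t(\tau\gamma)=\pi_t(\gamma)+pm$.

**Lemma 4.2.** *Let $|t-t'|=1$. Then $|\pi_t(\gamma)-\pi_{t'}(\gamma)|\le1$ for every $\gamma$. If $\pi_t(\gamma_1),\dots,\pi_t(\gamma_N)$ are distinct modulo $pm$, then*
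$$\Big|\sum_j\pi_t(\gamma_j)-\sum_j\pi_{t'}(\gamma_j)\Big|\le2 .$$

*Proof.* The boundary-compressing disc lies on one side of the surface. Pushing the new arcs to that side makes them disjoint from the old ones. Hence $e^t_{i-1}\le e^{t'}_i\le e^t_{i+1}$, which proves the first assertion.

At most two arcs change. Each has one endpoint pushed forward and one pushed backward. So $e^{t'}_i>e^t_i$ for at most two residues $i$ modulo $pm$, and $e^{t'}_i<e^t_i$ for at most two.

A position can fall from $i$ to $i-1$ only if $e_i$ increases. It can rise from $i$ to $i+1$ only if $e_{i+1}$ decreases. Thus at most two of the $N$ positions fall, and at most two rise. ∎

### Part 1

The boundary of $P$ consists of $m$ parallel curves of integer slope $p>0$. So the lifted corner that starts at point $i$ on $R_-$ finishes at point $i+m$ on $R_+$. The lifted corners overtaking a step $\nu$ are therefore indexed by the integer interval
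$$L(\nu)=\big(\pi_\sigma(\beta(\nu))-m,\ \pi_0(\alpha(\nu))\big],$$
which may be empty. In particular,
$$\pi_\sigma(\beta(\nu))-\pi_0(\alpha(\nu))\ge m-|L(\nu)|.\tag{4.3}$$

By Lemma 3.2, $L(\nu)$ is empty for a step of a product disc. For a step of a taut system it contains at most $a<pm$ residues modulo $pm$, so $|L(\nu)|\le a$. Lemma 4.2 and (4.1) now give, for every $t$,
$$\pi_t(\beta(\nu))-\pi_t(\alpha(\nu))\ \ge\ m-a-\sigma\ \ge\ 2.\tag{4.4}$$
Hence $\alpha(\nu)<\beta(\nu)$.

### Part 2

Write $\alpha_j,\beta_j,L_j$ for the data of $\nu_j$. By Part 1 and the hypothesis, $\alpha_j<\beta_j\le\alpha_{j+1}$.

Suppose that $j<k$, that $\nu_j$ and $\nu_k$ belong to the same taut system, and that $L_j\cap L_k\neq\emptyset$. Then $L_j\cup L_k$ is an interval of length at least
$$\pi_0(\alpha_k)-\pi_\sigma(\beta_j)+m\ \ge\ \pi_0(\beta_j)-\pi_\sigma(\beta_j)+m\ \ge\ m-\sigma\ >\ a .$$
It contains more than $a$ residues modulo $pm$, contrary to Lemma 3.2(b).

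So the intervals belonging to one system are pairwise disjoint. Since $L_{j+N}=L_j+pm$, Lemma 3.2 applied to the two systems gives
$$\sum_{j=1}^N|L_j|\le2a.\tag{4.5}$$

By (4.4), for each $t$ the sequence $\pi_t(\beta_j)$ is strictly increasing in $j$. Its terms for $1\le j\le N$ are therefore distinct modulo $pm$, and Lemma 4.2 applies at every stage. Together with (4.3), (4.5) and (4.1), this yields
$$
\begin{aligned}
pm&=\sum_{j=1}^N\big(\pi_0(\alpha_{j+1})-\pi_0(\alpha_j)\big)
\ \ge\ \sum_{j=1}^N\big(\pi_0(\beta_j)-\pi_0(\alpha_j)\big)\\
&\ge\sum_{j=1}^N\big(\pi_\sigma(\beta_j)-\pi_0(\alpha_j)\big)-2\sigma
\ \ge\ Nm-2a-2\sigma\ \ge\ Nm-2(m-2).\qquad\blacksquare
\end{aligned}
$$

## 5. Taut systems from homogeneous diagrams

Fix a reduced homogeneous diagram of $K$ on a sphere $S^2$, viewed from above. Let $G$ be its Seifert graph.

### Domains and blocks

A *domain* is a component $\Omega$ of the complement of the Seifert circles in $S^2$. A boundary circle of $\Omega$ is *black* if $\Omega$ is on its left, and *white* if $\Omega$ is on its right. Colours are always relative to a domain. Each crossing in $\Omega$ joins a black circle to a white one.

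Collapsing the discs complementary to $\Omega$ turns its crossings into a plane graph $G_\Omega$. Every block $B$ of $G$ lies in one $G_\Omega$. The *faces of $B$* are its faces as a plane graph. They are bounded by simple cycles, because $B$ is a block and not a bridge.

At a crossing both circles run the same way. So each edge of $B$ has a *front* face and a *rear* face.

A set of faces is *connected* if it is connected through shared edges. A *patch* is the set of faces on one side of a simple cycle of $B$. Equivalently, the set and its complement are both nonempty and connected.

### The surface

Cap the Seifert circles with disjoint discs in the ball below $S^2$. At each crossing $b$, draw the under-strand in $S^2$ as an arc joining the two circles. Call its endpoints the *black foot* and the *white foot* of $b$.

Place the half-twisted band above $S^2$, meeting $S^2$ only in the under-strand and the two attaching arcs. This gives a Seifert surface $F$ with $2g(F)=c-n+1$.

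At a positive crossing, the under-strand runs forward from the black foot to the white foot. The black foot is the rear endpoint of its attaching arc, and the white foot is the front endpoint of its attaching arc. At a negative crossing the two colours exchange roles.

A curve of positive slope is a right-handed helix about $K$. Going forward, it leaves the left-facing side of a Seifert disc, passes over $K$, and arrives at the right-facing side. So $R_-$ is the left-facing side.

### The discs

The Seifert discs cut the lower ball into balls $U_\Omega$, one under each domain. The ball $U_\Omega$ meets its black discs along $R_-$ and its white discs along $R_+$. On $\partial U_\Omega$, these discs and the under-strands form a copy of $G_\Omega$ with fat vertices.

Given a patch $Z$, follow its boundary cycle along the under-strands, crossing each Seifert disc by an arc from foot to foot. This curve bounds a disc in $U_\Omega$. Its intersection with $W$ is a disc $\Delta_Z$, whose *inside* is the side facing $Z$. It has the following properties.

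- **(D1)** It has one end for each edge $b$ of $\partial Z$, parallel to the under-strand. The adjacent side in $R_-$ starts at the black foot, and the adjacent side in $R_+$ starts at the white foot. The end is positive exactly when the front face of $b$ is on the $+$ side.
- **(D2)** Its sides are essential. All edges of the block have one sign, so each side separates the two bands of $\partial Z$ in its Seifert disc. The cycle $\partial Z$, drawn on $F$, therefore crosses it once.
- **(D3)** Discs of nested or disjoint patches can be made disjoint: push each curve slightly into its patch, smaller patches further. Discs from different blocks can also be made disjoint, since each block of $G_\Omega$ lies in one closed face of any other.

**Proposition 5.1.** *For each block $B$, let $h$ be an integer-valued function on its faces such that every nonempty set $\{h<t\}$ is connected. Let $\mathcal Z$ consist of the components of the sets $\{h\ge t\}$, for all $t>\min h$ and all blocks. Then each $Z\in\mathcal Z$ is a patch. The system $\Sigma=\bigcup_{Z\in\mathcal Z}\Delta_Z$ is taut if all its discs are co-oriented inward, and also if all are co-oriented outward.*

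Taking $h$ constant shows that $F$ is incompressible. The proof does not assume this.

*Proof.* Every component of $\{h\ge t\}$ is adjacent to the connected set $\{h<t\}$. So each component has connected complement and is a patch. Two members of $\mathcal Z$ in one block are nested or disjoint.

Reversing $K$ exchanges black with white and $R_+$ with $R_-$. It is therefore enough to treat the inward co-orientation. All homology is rational.

**Step 1: $W'$ is connected.** A small loop encircling a band $b$ of $B$ has intersection number $1_Z(\text{front of }b)-1_Z(\text{rear of }b)$ with $\Delta_Z$ when $Z$ is a patch of $B$. It has intersection number zero with the discs of other blocks.

The functions $1_Z$ for a block are linearly independent modulo constants. Indeed, they all vanish where $h$ is minimal, and a face of $Z$ on which $h|_Z$ is minimal belongs to no smaller member of $\mathcal Z$. So the discs are independent in $H_2(W,\partial W)$, and $W'$ is connected.

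**Step 2: it suffices to show that $H_1(V_+)\to H_1(W)$ is injective.** Alexander duality gives $H_2(W)=0$, and hence $H_2(W')=0$. Injectivity then gives $H_2(W',V_+)=0$. Also
$$\chi(V_+)=\chi(F)+|\mathcal Z|=\chi(W').$$
So $H_*(W',V_+)=0$.

The surface $V_-$ deformation retracts to the closure of $\partial W'\setminus V_+$. Lefschetz duality therefore gives $H_*(W',V_-)=0$. Thus both $V_\pm$ are connected, and their first homology injects into that of $W'$.

The boundary of a compressing disc for $V_\pm$ would then bound a subsurface $V_0\subset V_\pm$ of positive genus. The union of $V_0$ and the disc would bound in $W'$, since $H_2(W')=0$. Half of $H_1(V_0)$ would die in $W'$, a contradiction.

**Step 3: equations for a cycle in the kernel.** Let $z$ be a $1$-cycle in $V_+$ that is null-homologous in $W$. Push it off $A$ and regard it as a flow on the Seifert discs and bands of $R_+$ and on $\Sigma^+$. It does not cross a side of $\Sigma$ within $R_+$. It can enter $\Sigma^+$ only from the inside of a side, in a white disc.

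Let $z_b$ be the flow through the band $b$, from black to white. The block structure gives:

**(∗)** If $S$ is a vertex of a block $B$, the net flow into the Seifert disc $S$ through the bands and decomposing discs of $B$ is zero.

This holds because those attachments separate $S$, and everything attached beyond it, from the rest of $V_+$.

Suppose some $z_b\ne0$. The winding number of the Seifert circles about a domain increases by one when we cross a circle from right to left. Among the blocks with a nonzero $z_b$, choose $B$ whose domain has the largest winding number. Then no flow passes through the bands on the opposite side of a white circle of $B$.

An *angle* is a pair $\kappa=(w,f)$, where $w$ is a white vertex of $B$ and $f$ is an incident face of $B$. By (D3), take the disc $\Delta_f$ disjoint from $\Sigma$. Its side in $w$ cuts off, on the inside, a part of $w$ containing exactly one band $b(\kappa)$ of $B$. The map $\kappa\mapsto b(\kappa)$ is a bijection from angles to edges. Put $z_\kappa=z_{b(\kappa)}$.

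By (∗) and the choice of $B$, other blocks contribute no net flow to this part of $w$. So the flow across the side of $\Delta_f$ is $z_\kappa$. We obtain three families of equations.

- **(E1)** For each face $f$, we have $\sum_{\kappa=(w,f)}z_\kappa=0$. This is the equation $z\cdot\Delta_f=0$.
- **(E2)** For each black vertex $k$, the sum of $z_b$ over the edges of $B$ at $k$ is zero. This is (∗).
- **(E3)** If all faces at a white vertex $w$ have $h\ge t$, then the sum of $z_{(w,f)}$ over those with $h(f)=t$ is zero.

For (E3), we may assume some face at $w$ has $h=t$. The sides of the discs $\Delta_f$ bound a central polygon in $w$. Remove from it the inside of every side of $\Sigma$ that it contains. What remains is adjacent to exactly the angles with $h=t$, and it exchanges no flow with $\Sigma^+$. This proves (E3).

**Step 4: the equations force $z_b=0$.** Let $t$ be the least value of $h(f)$ among the angles $(w,f)$ with $z_{(w,f)}\neq0$.

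Let $\Gamma$ be the plane graph whose nodes are the white vertices and the faces of $B$, and whose edges are the angles. Each region of $\Gamma$ contains one black vertex. Give an edge $\kappa=(w,f)$, oriented from $f$ to $w$, the flow $z_\kappa$ if $h(f)=t$, and zero otherwise.

By (E1) and (E3), this flow is conserved except at white vertices incident to a face with $h<t$. Those faces and their white vertices form a connected subgraph of $\Gamma$. By changing the flow only on that subgraph, we can make it conserved everywhere.

A conserved flow on a plane graph is the difference of a potential on its regions. So there is a function $\phi$ on the black vertices with
$$\phi(k_\kappa)-\phi(k'_\kappa)=\begin{cases}z_\kappa& \text{if } h(f)=t,\\ 0&\text{if } h(f)>t.\end{cases}$$
Here $k_\kappa$ is the black end of $b(\kappa)$, and $k'_\kappa$ is the black end of the other edge of the angle. The signs are consistent because $B$ has one crossing sign, so $k_\kappa$ is always on the same side of the oriented edge $\kappa$.

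By (E2), $\sum_\kappa z_\kappa\phi(k_\kappa)=0$. We evaluate this sum face by face.

- A face with $h<t$ contributes zero, by the choice of $t$.
- A face with $h>t$ contributes zero by (E1), since $\phi$ is constant on its black vertices.
- A face with $h=t$, whose black vertices are $k_1,\dots,k_s$ in the appropriate cyclic order, contributes
$$\sum_i\big(\phi(k_i)-\phi(k_{i-1})\big)\phi(k_i)=\tfrac12\sum_i\big(\phi(k_i)-\phi(k_{i-1})\big)^2=\tfrac12\sum_{\kappa=(w,f)} z_\kappa^2 .$$

The total is positive, a contradiction. So all $z_b$ vanish.

Finally, consider the part of a white disc inside a side of $\Delta_Z$. By (∗), flow between this part and $\Delta_Z^+$ can be balanced only by discs of smaller patches in the same block. By induction on $|Z|$, all these flows vanish. So $z$ is homologous to a cycle supported in a disjoint union of discs, and it is zero in $H_1(V_+)$. ∎

## 6. A chain of steps in a positive diagram

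**Proposition 6.1.** *If the reduced diagram is positive, there are steps satisfying the hypotheses of Theorem 2.1(2) with $N=c-n+2$.*

*Proof.* We choose a spanning tree of $G$. We then construct one step for each edge outside the tree, and one for a single tree edge.

**The tree.** An *interval* of a Seifert circle $S$ is an arc between consecutive bands. It contains at most two feet: a white foot at its start and a black foot at its finish. Their bands lie on opposite sides of $S$.

We will mark one interval $\omega_S$ on each circle. The mark orders the bands on each side of $S$, as follows.

- On the side where $S$ is black, order the bands by their feet, going forward from just after $\omega_S$.
- On the side where $S$ is white, order them by their feet, going backward from just before $\omega_S$.

In each case a band with its foot on $\omega_S$ comes last. In each case the order is clockwise around the vertex $S$ of the relevant plane graph.

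Choose an innermost circle $r$ as root, so that $r$ has bands on only one side. Choose $\omega_r$ arbitrarily. Treat the other circles in order of increasing distance from $r$ in $G$. For each such circle $S$:

1. choose a neighbour $S^*$ closer to $r$;
2. let $t_S$ be the last edge, in the order at $S^*$, that joins $S^*$ to $S$;
3. let $\omega_S$ be the interval of $S$ containing the foot of $t_S$.

The edges $t_S$ form a spanning tree $T$, with the following property.

**(6.2)** If $S\ne r$, every band with a foot on $\omega_S$ belongs to $T$.

Indeed, such a band other than $t_S$ joins $S$ to a circle $S'$ that $S$ separates from $r$. So $S'^*=S$. The band is last in its order at $S$, so it equals $t_{S'}$.

**Edges outside the tree.** For each $b\notin T$ we will choose a co-oriented disc $\Delta_Z$ with a positive end at $b$, such that:

**(6.3)** At each endpoint of $b$, the other edge of the cycle $\partial Z$ comes later than $b$.

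If $b$ has the same endpoints as a tree edge $t_S$, use the cycle $b\cup t_S$. It gives a product disc, which we co-orient so that its end at $b$ is positive. Property (6.3) follows from the choice of $t_S$ and $\omega_S$.

For the remaining edges, work in one block $B$. The tree $T\cap B$ spans $B$ and is rooted at the vertex nearest to $r$. Walk around it from that vertex: list the edges of $B$ at the current vertex in order, descend on reaching a tree edge to a child, and return on reaching the parent edge. This traces the boundary of a thin neighbourhood of the tree.

The complement of that neighbourhood is a disc, which the non-tree edges cross disjointly. The walk meets each non-tree edge $b$ twice. Let $D_b$ be the set of faces touched between these two meetings. It is connected, and its faces are touched at no other time. The face $f_0$ where the walk starts lies in no $D_b$.

A non-tree edge that is not parallel to a tree edge has *type 1* if it is first met at its black end, and *type 2* otherwise. The set $D_b$ contains the front face of $b$ in type 1, and the rear face in type 2.

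Fix a type, and list its edges $b_1,b_2,\dots$ in order of first meeting. Define
$$h(f_0)=-1,\qquad h(f)=\max\big(\{0\}\cup\{i:f\in D_{b_i}\}\big)\quad\text{for }f\ne f_0 .$$
The non-tree edges are dual to a spanning tree on the faces, and $h$ does not increase along the path in that tree towards $f_0$. So every nonempty set $\{h<t\}$ is connected.

Apply Proposition 5.1 to all blocks at once. Type 1 gives a taut system $\Sigma_1$, co-oriented inward. Type 2 gives a taut system $\Sigma_2$, co-oriented outward.

For $b_i$, take the component $Z_i$ of $\{h\ge i\}$ containing $D_{b_i}$. A face touched before the first meeting with $b_i$ lies in no $D_{b_j}$ with $j\ge i$, so it lies outside $Z_i$. Hence $b_i\in\partial Z_i$. By (D1), the end of $\Delta_{Z_i}$ at $b_i$ is positive.

To check (6.3), let $x$ be the endpoint at which $b_i$ is first met, and let $y$ be the other endpoint.

- At $x$, both faces adjacent to an earlier edge are touched before the first meeting. Both lie outside $Z_i$.
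- The vertex $y$ is not an ancestor of $x$. Otherwise distance from $r$ would force $y=x^*$, making $b_i$ parallel to $t_x$. So the walk first reaches $y$ after its first meeting with $b_i$. Both faces adjacent to an earlier edge at $y$ therefore lie in $D_{b_i}\subset Z_i$.

In neither case does an earlier edge belong to $\partial Z_i$. This proves (6.3).

**One more step.** Take a block containing $r$, and let $b_*$ be its last edge at $r$. It is a tree edge, and one of its two faces is $f_0$.

The component of $\{h\ge0\}$ containing the other face is the same for both types. Its disc occurs in $\Sigma_1$ and in $\Sigma_2$ with opposite co-orientations. Choose the one whose end at $b_*$ is positive.

We now have $N=c-(n-1)+1$ positive ends, at distinct crossings. List their lifts $\nu_j$ in the order in which the lifted under-strands occur along $\lambda$. Then $\nu_{j+N}=\tau\nu_j$.

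**The steps are unlinked.** It remains to show $\beta(\nu_j)\le\alpha(\nu_{j+1})$. The side defining $\beta(\nu_j)$ starts earlier on $\lambda$ than the side defining $\alpha(\nu_{j+1})$. So it suffices to show that these lifted sides are disjoint or have the same direction.

The surface $\tilde F$ is a tree of Seifert discs joined by bands. The line $\lambda$ does not backtrack in this tree, because every circle meets at least two bands. If $\lambda$ runs along a band between the two starting points, the sides lie in different lifted discs and are disjoint.

Otherwise the starting points are the white and black feet on one interval $I$ of a circle $S$. This circle has bands on both sides, so $S\neq r$. Also $I\ne\omega_S$, by (6.2), since only one chosen crossing belongs to $T$. In particular neither crossing is $b_*$, whose feet lie on $r$ and on a marked interval.

So (6.3) applies to both crossings. The side from the black foot ends on an interval reached by going forward from $I$, no further than $\omega_S$. The side from the white foot ends on an interval reached by going backward from $I$, no further than $\omega_S$.

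If both sides end on $\omega_S$, they have the same direction. Otherwise their endpoints do not alternate around $S$, and they can be drawn disjointly. ∎

For a positive braid every block has two vertices, so only product discs occur in this construction.

## 7. Proofs of the main results

**Proof of Theorem B.** Use the surface $F$ of Section 5.

Suppose $b$ is a negative crossing. In its block, set $h=0$ on the rear face of $b$ and $h=1$ on all other faces. Take $h$ constant in the other blocks. With the inward co-orientation, Proposition 5.1 gives a taut system with a step $\nu$ at $b$.

At a negative crossing the white foot precedes the black foot. The two sides adjacent to $\nu$ lie in different Seifert discs, so they are disjoint. Hence $\beta(\nu)\le\alpha(\nu)$, contradicting Theorem 2.1(1).

So the diagram is positive. Proposition 6.1 and Theorem 2.1(2) give
$$pm\ \ge\ (c-n+2)m-2(m-2)=(c-n)m+4 .$$
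Finally, $c-n=2g(F)-1\ge2g(K)-1$. ∎

**Proof of Theorem A.** Let $K$ be nontrivial and homogeneous, and suppose $S^3_p(K)$ is reducible. By (Q1), $p$ is a nonzero integer. Mirroring preserves homogeneity, so assume $p>0$.

Choose a reducing sphere that meets the surgery solid torus in the least number $m$ of meridian discs. The exterior $X$ is irreducible with incompressible boundary, so $m\ge2$. By minimality, the sphere meets $X$ in an essential planar surface of slope $p$.

Theorem B gives $p>2g(K)-1$. By (Q2), $K$ is not hyperbolic. By (Q3), $K$ is a $(u,v)$-cable and $p=uv$. ∎

**Proof of Corollary C.** Apply Theorem B to the cabling annulus of the cable $K$, which has $m=2$ and slope $uv$. It shows that $K$ is positive and that $uv\ge2g(K)+1$. Substituting Schubert's formula $2g(K)=2u\,g(J)+(u-1)(v-1)$ gives the claim. ∎
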